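# The hydrodynamic limit of condensing zero-range processes and its generalized gradient structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the symmetric zero-range process with convergent jump rates and finite critical density, whose diffusive limit has been identified only for subcritical profiles. We determine this limit in every dimension and for arbitrary initial configurations of bounded mass. It is a generalized gradient flow whose energy is a Γ-limit built from the initial data.

As a consequence, the expected degenerate diffusion equation holds for supercritical profiles whenever the initial data satisfy a capacity condition, which is automatic in dimension one. In dimension $d\ge2$ the equation can fail, and we compute the evaporation term that corrects it. We also obtain local equilibrium and convergence of the entropy.

## 1. Introduction

A basic task in the theory of interacting particle systems is to derive a closed equation for the density. For the symmetric zero-range process, the entropy method [GPV, KL] leads to
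$$\partial_t\rho=\Delta\Phi(\rho),\tag{HD}$$
where $\Phi(\rho)$ is the mean jump rate in the equilibrium state of density $\rho$. This requires an equilibrium state at every density. For rates such as $g(k)=1+b/k$ with $b>2$, there is none above a critical density $\rho_c$, and the surplus gathers in a condensate [Eva, GSS]. The expected limit is then (HD) with $\Phi$ constant above $\rho_c$.

Stamatakis [Sta] proved this for subcritical profiles by the relative entropy method; see [DSZ] for two species. For general profiles, Loulakis and Stamatakis [LS] obtained an equation for generalized Young measures, but left open its reduction to an equation for the density. Attractive processes with prescribed slow sites are treated in one dimension in [SX]. To our knowledge, the limit for supercritical profiles has remained open in every dimension.

We settle this problem using two ideas from the work of Hoeksema and Tse [HT] on population dynamics. The first is to keep birth and death fluxes separate, and to express dissipation as a Hellinger distance between fluxes transported by the annihilation map. The second is to pass to the limit in an Energy-Dissipation Principle (EDP) with a one-way, non-quadratic dissipation potential, and to conclude by uniqueness of null-minimizers. The driving functional in [HT] is the entropy. Here a different one is needed, because a large pile carries negligible entropy per particle.

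**Outline.** The remainder of this section describes the model and the results. Section 2 concerns stationary states, and Section 3 compares the process with a deterministic lattice equation. EDP convergence is proved in Section 4, and the explicit limits are derived in Section 5.

### 1.1. Condensing zero-range processes

**Assumption 1.1.** The rate $g:\mathbb N_0\to[0,\infty)$ vanishes only at $0$. With $g(k)!=g(1)\cdots g(k)$,
$$\lim_{k\to\infty}g(k)=1,\qquad \sum_k \frac{k}{g(k)!}<\infty .$$

This covers $g(k)=1+b/k^\gamma$ for $\gamma=1$, $b>2$, and for $0<\gamma<1$, $b>0$. No monotonicity is assumed. We put $\bar g=\sup g$.

For $\varphi\in[0,1]$, let $\nu_\varphi$ be the probability measure on $\mathbb N_0$ proportional to $\varphi^k/g(k)!$, and let $R(\varphi)$ be its mean. Then
$$\nu_\varphi(g)=\varphi,\qquad \nu_\varphi(kg(k))=\varphi\,(R(\varphi)+1).\tag{1.1}$$
The map $R$ is an increasing homeomorphism from $[0,1]$ onto $[0,\rho_c]$, where $\rho_c=R(1)$. We set $\Phi(u)=R^{-1}(u_+\wedge\rho_c)$. For $0<\varphi<1$,
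$$\varphi=\mathrm{Cov}_{\nu_\varphi}(g(k),k)\le\bar g\,\mathrm{Var}_{\nu_\varphi}(k)=\bar g\varphi R'(\varphi),$$
so $\Phi$ is $\bar g$-Lipschitz.

On $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, let $(\eta_t)_{t\in[0,T]}$ be the process with generator $N^2\mathcal L$, where
$$\mathcal LF(\eta)=\sum_x\sum_{y\sim x}g(\eta(x))\,[F(\eta-\delta_x+\delta_y)-F(\eta)].$$
Its law at time $t$ is $\mathsf P^N_t$. We identify functions on $\mathbb T_N$ with step functions on the unit torus $\mathbb T^d$, and write $\langle\cdot,\cdot\rangle$ for the product in $L^2(\mathbb T^d)$. The initial configurations $\eta^N$ are deterministic and satisfy
$$\langle\eta^N,1\rangle\le M.$$
Limits are taken along an arbitrary sequence $N\to\infty$.

Let $\Delta_Nv(x)=N^2\sum_{y\sim x}(v(y)-v(x))$. We first show that, whatever the initial configuration, the process follows the lattice equation
$$\dot u^N=\Delta_N\Phi(u^N),\qquad u^N_0=\eta^N.\tag{HD$_N$}$$
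For $e$ of mean zero, put $\|e\|_{-1}^2=\langle e,(-\Delta_N)^{-1}e\rangle$.

**Theorem 1.2** (cf. Theorem 3.1). *We have*
$$\lim_{N\to\infty}\ \sup_{\langle\eta^N,1\rangle\le M}\ \sup_{t\le T}\ \mathbb E\|\eta_t-u^N_t\|^2_{-1}=0 .$$

### 1.2. Gradient-flow formulation

Our state variable is the accumulated shortfall of the jump rate from its critical value,
$$z^N_t=\int_0^t\big(1-\Phi(u^N_s)\big)\,ds,\qquad\text{so that}\qquad u^N_t=\eta^N-\Delta_Nz^N_t .$$
Let $\mathcal K=\{z\in L^2(\mathbb T^d):0\le z\le T\}$ and $\mathcal E_N(z)=\langle z,-\Delta_Nz\rangle$. The energy is
$$\mathcal F_N(z)=\tfrac12\mathcal E_N(z)+\langle\eta^N-\rho_c,z\rangle$$
for step functions in $\mathcal K$, and $+\infty$ otherwise. The dissipation is given by the Legendre pair
$$\Psi(v)=\int_0^v\big(\rho_c-R(1-s)\big)\,ds,\qquad \Psi^*(\xi)=\int_0^\xi\big(1-\Phi(\rho_c-s)\big)\,ds,$$
with $\Psi=+\infty$ outside $[0,1]$.

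**Definition 1.3.** Let $\mathcal F$ be proper, convex and lower semicontinuous on $L^2(\mathbb T^d)$. A measurable pair $(z,\xi)$ is *admissible* if $z_t=\int_0^t\dot z_s\,ds$ with $0\le\dot z\le1$, if $0\le\xi\le\rho_c$, and if $-\xi_t\in\partial\mathcal F(z_t)$ for a.e. $t$. Its *EDP-functional* is
$$\mathcal I(z,\xi)=\int_0^T\!\!\int\big(\Psi(\dot z)+\Psi^*(\xi)\big)\,dx\,dt+\mathcal F(z_T)-\mathcal F(0).$$
A *gradient-flow solution* is an admissible pair with $\mathcal I(z,\xi)=0$.

### 1.3. Convergence results

By the compactness theorem for Γ-convergence on separable metric spaces [DM, Theorem 8.5], every sequence of initial configurations has a subsequence along which
$$\eta^Ndx\to\mu_0\ \text{ narrowly},\qquad \mathcal F_N\xrightarrow{\ \Gamma\ }\mathcal F\ \text{ in }L^2(\mathbb T^d).\tag{1.2}$$
The next theorem therefore describes all possible limits. For a bounded local function $F$, let
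$$F^k_t(x)=k^{-d}\sum_{y\in x+B_k}F(\tau_y\eta_t),\qquad B_k=\{1,\dots,k\}^d,$$
where $\tau_y$ is the shift.

**Theorem 1.4** (Hydrodynamic limit). *Assume (1.2). Then $\mathcal F$ has a unique gradient-flow solution $(z,\xi)$. With $\mu_t=\mu_0-\Delta z_t$ and $\varphi=1-\dot z$, the following hold.*

1. *For every $\zeta\in C(\mathbb T^d)$, $\ \mathbb E\sup_{t\le T}\big|\langle\eta_t,\zeta\rangle-\int\zeta\,d\mu_t\big|\to0$.*
2. *For every bounded local $F$,*
$$\lim_{k\to\infty}\limsup_{N\to\infty}\mathbb E\int_0^T\!\!\int\big|F_t^k(x)-\nu^{\otimes}_{\varphi_t(x)}(F)\big|\,dx\,dt=0.$$
3. *$N^{-d}\mathrm{Ent}(\mathsf P^N_t|\nu_1^\otimes)-\int\mathrm{Ent}(\nu_{\varphi_t(x)}|\nu_1)\,dx\to0$ in $L^1(0,T)$.*

Write $z_N\rightsquigarrow z$ if the step functions $z_N$ are uniformly bounded, $\sup_N\mathcal E_N(z_N)<\infty$, and $z_N\to z$ in $L^2$.

**Definition 1.5.** The sequence $(\eta^N)$ is *diffuse* if $\langle\eta^N,y_N\rangle\to0$ whenever $y_N\rightsquigarrow0$.

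Uniformly integrable sequences are diffuse. For $d=1$ every sequence of bounded mass is diffuse, since $y_N\rightsquigarrow0$ then implies uniform convergence.

**Theorem 1.6** (Supercritical profiles). *Let $(\eta^N)$ be diffuse, with $\eta^Ndx\to\rho_0\,dx$ for some $\rho_0\in L^1$. Then the conclusions of Theorem 1.4 hold with $\mu_t=\rho_t\,dx$ and $\varphi=\Phi(\rho)$. Here $\rho$ is the unique non-negative element of $L^\infty(0,T;L^1)$ that satisfies $\rho_t=\rho_0+\Delta\int_0^t\Phi(\rho_s)\,ds$ in distributions.*

By conditioning, the empirical density also converges in probability for random initial data that converge to $\rho_0$ in probability and satisfy $\sup_N\mathbb E\langle(\eta^N)^p,1\rangle<\infty$ for some $p>1$.

To see what happens for large piles, let $\ell=\ell_N$ divide $N$, with $\ell\to\infty$ and $\ell/N\to0$. Given a smooth $\sigma\ge0$, put $\beta^N(x)=\lfloor\ell^d\sigma(x/N)\rfloor$ for $x\in\ell\mathbb Z^d$, and $\beta^N(x)=0$ elsewhere. Let $G_\ell$ be the mean-zero Green function of the unscaled lattice Laplacian on $\mathbb T_\ell$, and suppose that
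$$\lambda_N:=\frac{N^2}{\ell^dG_\ell(0)}\to\lambda\in[0,\infty].$$
Recall that $G_\ell(0)$ is of order $\ell$, $\log\ell$ and $1$ for $d=1$, $d=2$ and $d\ge3$ respectively. Thus $0<\lambda<\infty$ corresponds to piles of order $N^2/\log N$ for $d=2$, and of order $N^2$ for $d\ge3$.

**Theorem 1.7** (Evaporating condensates). *Let $\eta^N=\alpha^N+\beta^N$, where $(\alpha^N)$ is a diffuse sequence of configurations with $\alpha^Ndx\to\rho_0\,dx$.*

*If $\lambda=\infty$, then $(\eta^N)$ is diffuse, and Theorem 1.6 applies with initial profile $\rho_0+\sigma$.*

*If $\lambda<\infty$, the conclusions of Theorem 1.4 hold with $\varphi=\Phi(\rho)$ and $\mu_t=(\rho_t+(\sigma-\lambda z_t)_+)\,dx$. Here $\rho\ge0$ is the unique solution in $L^\infty(0,T;L^1)$ of*
$$\rho_t=\rho_0-\Delta z_t+(\lambda z_t)\wedge\sigma,\qquad z_t=\int_0^t(1-\Phi(\rho_s))\,ds.\tag{1.3}$$

In terms of the condensate density $c=(\sigma-\lambda z)_+$, system (1.3) reads
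$$\partial_t\rho=\Delta\Phi(\rho)+\lambda(1-\Phi(\rho))\mathbf 1_{c>0},\qquad \partial_tc=-\lambda(1-\Phi(\rho))\mathbf 1_{c>0}.$$

In particular, (HD) can fail in every dimension $d\ge2$. Take $\lambda<\infty$, $\rho_0=0$, and a non-constant $\sigma$ with values in $(0,\rho_c)$. Then $\int\rho_t\le\lambda t$, so $\mu_t-\mu_0=O(t^2)$ in distributions. The solution of (HD) starting from $\sigma$ is classical and has initial velocity $\Delta\Phi(\sigma)\ne0$.

**Comments.** Several other tools in the proof are borrowed.

- The entropy production estimate in a box goes back to Holley [Hol].
- Comparison with a discretized equation in a Hilbert norm follows Chang and Yau [CY] and Funaki and Spohn [FS].
- The variable $z$ is a Duvaut transform [Duv].
- The lower semicontinuity scheme originates in [SS]; see [Ste] for doubly nonlinear equations.
- The term containing $\lambda$ is a Cioranescu–Murat term, and we compute it with their oscillating test functions [CM].
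- Entropy convergence for non-condensing models is due to Kosygina [Kos].

The main new steps are a bound on the mean jump rate at every single site (Theorem 2.1(ii)), which controls the condensate, and uniqueness for an arbitrary Γ-limit (Lemma 4.2). We do not treat asymmetric jumps or rates without a limit.

### 1.4. Notation

We write $\mathrm{Ent}$ for relative entropy and $\nu_\varphi^\otimes$ for product measures. For finite measures on a countable set, $H^2(a,b)=\sum(\sqrt a-\sqrt b)^2$. We put $\mathcal E(z)=\int|\nabla z|^2$, and use $\mathcal E$ and $\mathcal E_N$ also for the associated bilinear forms.

We use two standard facts about discrete gradients.

- A sequence that is bounded in $L^2$ and has bounded $\mathcal E_N$ is precompact in $L^2$. Its limits lie in $H^1$, and its discrete gradients converge weakly along convergent subsequences.
- The cell averages $w_N$ of $w\in H^1$ satisfy $\mathcal E_N(w_N)\le\mathcal E(w)$, and their discrete gradients converge strongly to $\nabla w$.

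## 2. Stationary states

To include condensates, we work on the compact space $\mathbb X=(\mathbb N_0\cup\{\infty\})^{\mathbb Z^d}$, with $g(\infty)=1$ and $\infty\pm1=\infty$. Then $\mathcal L$ maps continuous local functions to continuous local functions. A probability measure $\mathsf P$ on $\mathbb X$ is *stationary* if $\mathsf P(\mathcal LF)=0$ for all such $F$. Configurations on $\mathbb T_N$ are extended periodically to $\mathbb Z^d$.

**Theorem 2.1.** *Let $\mathsf P$ be stationary.*

*(i) If $\mathsf P$ is translation invariant and $\mathsf P(\eta(0)=\infty)=0$, then it is a mixture of the measures $\nu_\varphi^\otimes$, $\varphi\in[0,1]$.*

*(ii) Without further assumptions, $\mathsf P[g(\eta(x))]\le1$ for every $x$.*

### 2.1. Birth and death fluxes

For a law $\mathsf P$ with finite occupation numbers, transport the death flux at $x$ by the annihilation map:
$$\vartheta_x(F)=\mathsf P[g(\eta(x))F(\eta-\delta_x)].$$
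This measure has mass at most $\bar g$. Write the marginal of $\mathsf P$ on a finite set $B$ as $U\pi$, where $\pi(\omega)=\prod_{x\in B}1/g(\omega(x))!$. For functions on $\mathbb N_0^B$, let $F^x(\omega)=F(\omega+\delta_x)$.

Since $\pi(\omega+\delta_x)g(\omega(x)+1)=\pi(\omega)$, the marginal of $\vartheta_x$ on $B\ni x$ is $U^x\pi$. The jumps along an edge $\{x,y\}\subset B$ therefore contribute
$$-\sum_\omega\pi\,(U^x-U^y)(F^x-F^y)\tag{2.1}$$
to $\mathsf P(\mathcal LF)$. We will combine this with
$$(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2.\tag{2.2}$$

*Proof of Theorem 2.1(i).* Take $B=B_n$. By dominated convergence, $\mathsf P(\mathcal LF)=0$ for every bounded $F$ on $\mathbb N_0^B$. Let $F$ be the truncation of $\log U$ to $[-K,K]$.

An edge from $x\in B$ to $y\notin B$ contributes a death term and a birth term,
$$\sum_\omega\pi\,U^x(F-F^x)+\sum_\omega\pi\,U\kappa\,(F^x-F),\qquad \kappa(\omega)=\mathsf P[g(\eta(y))\mid\omega]\le\bar g.$$
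As $b\log_+(a/b)\le a$, their sum is at most $1+\bar g^2$. Letting $K\to\infty$ in (2.1) by monotone convergence and using (2.2), we find
$$\sum_{\{x,y\}\subset B_n,\ x\sim y}H^2(\vartheta_x|_{B_n},\vartheta_y|_{B_n})\le Cn^{d-1}.$$

Fix a box $B'$ containing $0$ and a unit vector $e$. For large $n$, at least $n^d/2$ translates of $B'$ lie in $B_n$. Since $H^2$ decreases under projections, translation invariance gives $H^2(\vartheta_0|_{B'},\vartheta_e|_{B'})\le C/n$. Hence all the measures $\vartheta_x$ coincide.

If $F$ is bounded, local and independent of $\eta(y)$, it follows that $\vartheta_x(F)=\mathsf P[g(\eta(y))F]$. Averaging over $y$ and applying the ergodic theorem gives
$$\vartheta_x=\varphi\,\mathsf P,\qquad \varphi(\eta):=\limsup_k k^{-d}\sum_{y\in B_k}g(\eta(y)).$$
The variable $\varphi$ is unaffected by changes of finitely many coordinates. The conditional law $p$ of $\eta(x)$ given the other coordinates thus satisfies $g(k+1)p(k+1)=\varphi p(k)$. Summability forces $\varphi\le1$, and then $p=\nu_\varphi$. Given $\varphi$, the coordinates are therefore independent with law $\nu_\varphi$. ∎

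### 2.2. A maximum principle

*Proof of Theorem 2.1(ii).* The stationary measures form a compact, convex, shift-invariant set. Let $\theta$ be the maximum of $\mathsf P[g(\eta(0))]$ on this set, and suppose that $\theta>1$.

Consider any stationary $\mathsf P$ and any $x$ with $\mathsf P[g(\eta(x))]=\theta$. The functions $\chi_K=(\eta(x)/K)\wedge1$ converge to $\mathbf 1_{\eta(x)=\infty}$, and $\mathcal L(\chi_KF)=\chi_K\mathcal LF+O(1/K)$. So the restrictions of $\mathsf P$ to $\{\eta(x)=\infty\}$ and to its complement are multiples of stationary measures. With $p=\mathsf P(\eta(x)=\infty)$ this gives $\theta\le p+(1-p)\theta$, and hence $p=0$.

Testing stationarity with $\eta(x)\wedge K$ and letting $K\to\infty$ now yields
$$\sum_{y\sim x}\mathsf P[g(\eta(y))]=2d\,\theta .$$
The maximum is therefore attained at all neighbours of $x$, and by induction at all sites.

A limit of spatial averages of $\mathsf P$ is stationary, translation invariant and again a maximizer. By the argument above it has no infinite coordinates. Part (i) and (1.1) then give $\theta\le1$, a contradiction. ∎

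**Corollary 2.2.** *As $N\to\infty$,*
$$\delta_N:=\sup_{\eta^N}\ \sup_{x,\ t\le T}\int_0^t\big(\mathbb E\,g(\eta_s(x))-1\big)\,ds\to0.$$

*Proof.* Clearly $\delta_N\ge0$. Suppose that the integral exceeds $\delta>0$ along a sequence $(\eta^N,x_N,t_N)$. Then $t_N\ge\delta/\bar g$. The average $\bar{\mathsf P}_N$ over $[0,t_N]$ of the laws of $\tau_{x_N}\eta_s$ satisfies $|\bar{\mathsf P}_N(\mathcal LF)|\le2\|F\|_\infty/(N^2t_N)$ for local $F$ and large $N$. Any limit point is stationary and has mean rate at least $1+\delta/T$ at the origin, contradicting Theorem 2.1(ii). ∎

## 3. The lattice equation

Equation (HD$_N$) has a Lipschitz right-hand side and preserves positivity and mass. We set
$$f^N=\Phi(u^N),\qquad c^N=(u^N-\rho_c)_+,\qquad\text{so that}\qquad u^N=R(f^N)+c^N.$$

**Theorem 3.1.** *For every sequence with $\langle\eta^N,1\rangle\le M$, we have $\sup_{t\le T}\mathbb E\|\eta_t-u_t^N\|_{-1}^2\to0$. Moreover, assertions 1–3 of Theorem 1.4 hold with $u^N_tdx$ in place of $\mu_t$ and $f^N$ in place of $\varphi$.*

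Since the sequence is arbitrary, this contains Theorem 1.2.

### 3.1. A priori estimates

**Lemma 3.2.** *For each $x$, the function $t\mapsto c^N_t(x)$ is non-increasing, and $c^N_tz^N_t=0$. For every unit vector $e$,*
$$\int_0^T\|f^N_t(\cdot+e)-f_t^N\|_{L^1}\,dt\le\frac CN,\qquad \int_0^T\|\dot f^N_t\|_{L^1}\,dt\le CN.\tag{3.1}$$

*Proof.* If $u^N_t(x)>\rho_c$, then $f^N_t$ takes its maximal value $1$ at $x$, so $\dot u^N_t(x)\le0$. This proves the monotonicity. If $c^N_t(x)>0$, it follows that $f^N_s(x)=1$ for all $s\le t$, so $z^N_t(x)=0$.

Let $W(u)=\int_0^u\Phi\le u$. Then $\frac d{dt}\langle W(u^N),1\rangle=-\mathcal E_N(f^N)$, whence $\int_0^T\mathcal E_N(f^N_t)\,dt\le M$. This gives the first bound in (3.1). The second follows from the first and $|\dot f^N|\le\bar g|\Delta_Nf^N|$. ∎

### 3.2. Proof of Theorem 3.1

We drop the index $N$ from $u$, $f$ and $c$.

*Step 1: evolution of the distance.* Let $G=G_N$ act as the inverse of the unscaled operator $-\Delta$ on functions of mean zero. The sum of $(\delta_y-\delta_x)\cdot G(\delta_y-\delta_x)$ over the $dN^d$ edges is the trace of $-\Delta G$, which equals $N^d-1$. By symmetry, each jump has squared norm at most $N^{-d-2}/d$. The total jump rate is $2dN^{d+2}\langle g(\eta),1\rangle$, so Dynkin's formula gives
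$$\tfrac12\mathbb E\|\eta_t-u_t\|_{-1}^2\le-\mathbb E\int_0^t\big\langle(g(\eta_s)-f_s)(\eta_s-u_s)-g(\eta_s),1\big\rangle\,ds .\tag{3.2}$$

Put $\varepsilon_K=\sup_{k>K}|g(k)-1|$ and
$$Q_K(k,f)=(g(k)-f)(k\wedge K-R(f))-g(k).$$
Because $f\le1$, and $f=1$ wherever $c>0$, we have pointwise
$$(g(\eta)-f)(\eta-u)-g(\eta)\ \ge\ Q_K(\eta,f)-\varepsilon_K\eta-c\,(g(\eta)-1).$$
By Lemma 3.2, the superlevel sets of the deterministic function $s\mapsto c_s(x)$ are initial intervals. The layer-cake formula gives
$$\int_0^tc_s(x)\big(\mathbb E\,g(\eta_s(x))-1\big)\,ds\le c_0(x)\,\delta_N .$$

Given times $t_N\le T$, define measures on $\mathbb X\times[0,1]$ by
$$\Lambda_N(F)=\int_0^{t_N}N^{-d}\sum_x\mathbb E\,F(\tau_x\eta_s,f_s(x))\,ds .$$
With $Q_K$ evaluated at $\eta(0)$, inequality (3.2) becomes
$$\tfrac12\mathbb E\|\eta_{t_N}-u_{t_N}\|_{-1}^2+\Lambda_N(Q_K)\le\varepsilon_KMT+M\delta_N .\tag{3.3}$$

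*Step 2: passage to the limit.* Pass to a subsequence with $\Lambda_N\to\Lambda$. Since $\Lambda(\eta(0))\le MT$, the coordinate $\eta(0)$ is finite $\Lambda$-a.e.

Let $a\in C^1([0,1])$ and let $F$ be continuous and local. Differentiating $a(f_s(x))\,\mathbb EF(\tau_x\eta_s)$ in time and using the second bound in (3.1), we get $\Lambda_N(a\,\mathcal LF)=O(1/N)$. The first bound gives $\Lambda_N(a\,(F\circ\tau_e-F))=O(1/N)$.

Countably many $F$ suffice to test both properties. So under $\Lambda$, the conditional law of $\eta$ given $f$ is a.e. stationary and translation invariant. By Theorem 2.1(i), there is a finite measure $\mathsf m$ on $[0,1]^2$ with
$$\Lambda=\int\nu_\varphi^\otimes\otimes\delta_f\ \mathsf m(d\varphi,df).$$
Dominated convergence and (1.1) yield
$$\lim_{K\to\infty}\Lambda(Q_K)=\int(\varphi-f)(R(\varphi)-R(f))\,d\mathsf m\ \ge0 .$$

The function $Q_K$ is continuous. We may thus let $N\to\infty$ and then $K\to\infty$ in (3.3), using Corollary 2.2. It follows that the distance tends to zero and that $\varphi=f$ holds $\mathsf m$-a.e. As the times $t_N$ and the subsequence were arbitrary, the first claim is proved.

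*Step 3: density and local equilibrium.* For smooth $\zeta$, Step 2 shows that $\langle\eta_t-u_t,\zeta\rangle\to0$ in $L^2(\mathbb P)$ at each time. Since $g$ is bounded, this process is the sum of a $C_\zeta$-Lipschitz function of time and a martingale with variance $O(N^{-d})$. A finite time grid and Doob's inequality give assertion 1. The mass bound extends it to continuous $\zeta$.

For assertion 2, take $t_N=T$. The function $|k^{-d}\sum_{y\in B_k}F(\tau_y\eta)-\nu_f^\otimes(F)|$ is bounded and $\Lambda$-a.e. continuous. Since $\varphi=f$ holds $\mathsf m$-a.e., its $\Lambda$-integral vanishes as $k\to\infty$ by the law of large numbers.

*Step 4: entropy.* Since $g(k)\to1$, we have $-\log\nu_1(k)=o(k)$. In particular, $\mathrm{Ent}(\mathsf P_0^N|\nu_1^\otimes)\le CN^d$. Let $\vartheta_{x,t}$ be the fluxes of $\mathsf P^N_t$. Differentiating the entropy and using (2.1) and (2.2) on $\mathbb T_N$ gives
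$$\int_0^TN^{-d}\sum_{x\sim y}H^2(\vartheta_{x,t},\vartheta_{y,t})\,dt\le CN^{-2}.\tag{3.4}$$

Order the sites lexicographically, and let $p_{x,t}$ be the conditional law of $\eta_t(x)$ given the earlier coordinates. Then
$$\mathrm{Ent}(\mathsf P_t^N|\nu_1^\otimes)=\sum_x\mathbb E\,\mathrm{Ent}(p_{x,t}|\nu_1).$$
For all but a fraction $O(k/N)$ of the sites $x$, every $y\in x+B_k$ comes after $x$. In that case $\vartheta_{y,t}$ agrees with $g(\eta(y))\mathsf P_t^N$ on the $\sigma$-field of the coordinates up to and including $x$. Computing the total variation of $\vartheta_{x,t}-f_t(x)\mathsf P^N_t$ on this $\sigma$-field, we obtain
$$\begin{aligned}\mathbb E\sum_j\big|g(j+1)p_{x,t}(j+1)-f_t(x)p_{x,t}(j)\big|\le{}&k^{-d}\sum_{y\in x+B_k}\|\vartheta_{x,t}-\vartheta_{y,t}\|_{TV}\\&+\mathbb E\Big|k^{-d}\sum_{y\in x+B_k}g(\eta_t(y))-f_t(x)\Big|.\end{aligned}$$

Average over $(t,x)$, and let $N\to\infty$ and then $k\to\infty$. The first term vanishes by (3.4), the triangle inequality and $\|\vartheta-\vartheta'\|_{TV}\le2\sqrt{\bar g}\,H(\vartheta,\vartheta')$. The second vanishes by Step 3.

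The mean of $p_{x,t}$ has average at most $M$, and laws with bounded mean form a compact set in total variation. The only probability measure solving $g(j+1)p(j+1)=fp(j)$ is $\nu_f$. Hence $\|p_{x,t}-\nu_{f_t(x)}\|_{TV}\to0$ in $\mathbb P\otimes dt\otimes dx$-measure.

The functional $\mathrm{Ent}(\cdot|\nu_1)$ is continuous on sets of bounded mean, because the Shannon entropy is and $-\log\nu_1(k)=o(k)$. For every $\varepsilon>0$ it also satisfies $0\le\mathrm{Ent}(p|\nu_1)\le C_\varepsilon+\varepsilon\sum_jjp(j)$, which gives uniform integrability. Assertion 3 follows. ∎

## 4. EDP convergence

Throughout this section we assume (1.2).

**Theorem 4.1.** *The functional $\mathcal F$ has exactly one gradient-flow solution $(z,\xi)$. Moreover, $z^N\to z$ in $C([0,T];L^2)$, and $\dot z^N\to\dot z$ in $L^2((0,T)\times\mathbb T^d)$.*

### 4.1. Variational characterization

The Γ-limit $\mathcal F$ is convex and lower semicontinuous, with domain in $\mathcal K\cap H^1$. From $\mathcal F_N(0)=0$ and $\mathcal F_N(z)\ge-\rho_c\int z$ we get $\mathcal F(0)=0$. Thus the initial state is always well prepared.

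We use the chain rule [Bre, Lemme 3.3]. It states that if $z\in H^1(0,T;L^2)$, $\xi\in L^2(0,T;L^2)$ and $-\xi_t\in\partial\mathcal F(z_t)$ a.e., then $t\mapsto\mathcal F(z_t)$ is absolutely continuous on $[0,T]$ with derivative $-\langle\xi_t,\dot z_t\rangle$. For admissible pairs this gives
$$\mathcal I(z,\xi)=\int_0^T\!\!\int\big(\Psi(\dot z)+\Psi^*(\xi)-\xi\dot z\big)\ge0,$$
with equality exactly when
$$\dot z=1-\Phi(\rho_c-\xi)\quad\text{a.e.}\tag{4.1}$$

Put $\xi^N=(\rho_c-u^N)_+$. For a step function $y\in\mathcal K$, convexity and $c^Nz^N=0$ give
$$\mathcal F_N(y)-\mathcal F_N(z^N_t)\ge\langle c_t^N-\xi_t^N,y-z_t^N\rangle\ge-\langle\xi_t^N,y-z_t^N\rangle.\tag{4.2}$$
The pair $(z^N,\xi^N)$ also satisfies (4.1), so it is a gradient-flow solution for $\mathcal F_N$.

**Lemma 4.2.** *The functional $\mathcal F$ has at most one gradient-flow solution.*

*Proof. Step 1: an inequality for subgradients.* Let $-\xi\in\partial\mathcal F(z)$, $-\xi'\in\partial\mathcal F(z')$ and $0\le w\in H^1$. Set $\zeta=(z-z'-w)_+$. We claim that
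$$\langle\xi-\xi',\zeta\rangle+\tfrac12\mathcal E(w+\zeta)-\tfrac12\mathcal E(w)\le0.\tag{4.3}$$

First consider step functions $z,z'\in\mathcal K$ and $w\ge0$. Both $z-\zeta/2$ and $z'+\zeta/2$ lie in $\mathcal K$. Since $\mathcal E_N(v_+,v_-)\le0$ for every $v$, we have $\mathcal E_N(z-z',\zeta)\ge\mathcal E_N(w+\zeta,\zeta)$. The linear parts of $\mathcal F_N$ cancel in the following sum, so
$$\begin{aligned}\mathcal F_N(z-\tfrac\zeta2)+\mathcal F_N(z'+\tfrac\zeta2)-\mathcal F_N(z)-\mathcal F_N(z')&=-\tfrac12\mathcal E_N(z-z',\zeta)+\tfrac14\mathcal E_N(\zeta)\\&\le-\tfrac12\mathcal E_N(w,\zeta)-\tfrac14\mathcal E_N(\zeta).\end{aligned}$$

Apply this to recovery sequences for $z$ and $z'$ and to the cell averages $w_N$ of $w$. The corresponding functions satisfy $\zeta_N\rightsquigarrow\zeta$. Hence $\mathcal E_N(w_N,\zeta_N)\to\mathcal E(w,\zeta)$ and $\liminf\mathcal E_N(\zeta_N)\ge\mathcal E(\zeta)$, and the inequality passes to $\mathcal F$ and $\mathcal E$. The subgradient inequalities bound its left side from below by $\frac12\langle\xi-\xi',\zeta\rangle$. This proves (4.3).

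*Step 2: the running maximum.* Given two solutions, let $y=z-z'$ and $h=\xi-\xi'$, with $y_t=0$ for $t\le0$. Then $|\dot y|\le1$ and $|h|\le\rho_c$, and (4.1) gives $\dot y\le\bar g\,h_+$.

For $0<s<\tau$, consider the times $t_j=s+j\tau\le T$, $j\ge0$, and put
$$e_j=|y_{t_j}-y_{t_j-\tau}-\tau\dot y_{t_j}|.$$
The average of $\sum_j\|e_j\|_{L^1}$ over $s$ equals $\int_0^T\|\tau^{-1}(y_t-y_{t-\tau})-\dot y_t\|_{L^1}dt$, which vanishes as $\tau\to0$. We can therefore choose $s=s(\tau)$ such that $\sum_j\|e_j\|_{L^1}\to0$, and such that (4.1) and the subgradient relations hold at every $t_j$.

Set $w_{-1}=0$, $w_j=w_{j-1}\vee y_{t_j}$ and $\zeta_j=w_j-w_{j-1}$. Summing (4.3) with $w=w_{j-1}$ gives
$$\sum_j\langle h_{t_j},\zeta_j\rangle\le0 .$$
Since $0\le\zeta_j\le(y_{t_j}-y_{t_j-\tau})_+$, we have $\zeta_j\le\tau$ and $\zeta_j\le\tau\bar g\,(h_{t_j})_++e_j$. These bounds imply, pointwise,
$$h_{t_j}\zeta_j\ge\frac{\zeta_j^2}{\tau\bar g}-\Big(\frac1{\bar g}+\rho_c\Big)e_j .$$
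Thus $\tau^{-1}\sum_j\|\zeta_j\|_{L^2}^2\to0$. By the Cauchy–Schwarz inequality, $\max_j(y_{t_j})_+=\sum_j\zeta_j$ tends to zero in $L^2$.

As $y$ is Lipschitz in time, we conclude that $y\le0$, and by symmetry $y=0$. Finally, (4.1) determines $\xi\in[0,\rho_c]$. ∎

### 4.2. Proof of the hydrodynamic limit

*Proof of Theorem 4.1.* The energy decreases along $z^N$, so $\mathcal E_N(z^N_t)\le2\rho_cT$. Also $0\le\dot z^N\le1$. By the Arzelà–Ascoli theorem, along a subsequence $z^N\to z$ in $C([0,T];L^2)$, while $\dot z^N\rightharpoonup\dot z$ and $\xi^N\rightharpoonup\xi$ in $L^2$.

For $y$ in the domain of $\mathcal F$, insert a recovery sequence in (4.2) and integrate over an interval $J$. The Γ-liminf inequality and Fatou's lemma give
$$\int_J\big(\mathcal F(y)-\mathcal F(z_t)+\langle\xi_t,y-z_t\rangle\big)\,dt\ge0 .$$
Hence $-\xi_t\in\partial\mathcal F(z_t)$ at every common Lebesgue point of $t\mapsto\xi_t$ and $t\mapsto\mathcal F(z_t)$. So $(z,\xi)$ is admissible.

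Each of the three terms $\iint\Psi(\dot z^N)$, $\iint\Psi^*(\xi^N)$ and $\mathcal F_N(z^N_T)$ satisfies a liminf inequality, and their sum is zero. Therefore $\mathcal I(z,\xi)\le0$, and $(z,\xi)$ is a gradient-flow solution. By Lemma 4.2 the whole sequence converges.

Since $\mathcal I(z,\xi)=0$, each of the three terms converges. Together with lower semicontinuity, this gives
$$\limsup_N\iint\Big(\tfrac12\Psi(\dot z^N)+\tfrac12\Psi(\dot z)-\Psi\big(\tfrac{\dot z^N+\dot z}2\big)\Big)\le0 .$$
The function $\Psi$ is continuous and strictly convex on $[0,1]$. Thus $\dot z^N\to\dot z$ in measure, and hence in $L^2$. ∎

*Proof of Theorem 1.4.* By Theorem 4.1, $u^N_t=\eta^N-\Delta_Nz_t^N$ converges to $\mu_t$ in distributions, uniformly in $t$. The mass bound makes this convergence narrow. Moreover, $f^N=1-\dot z^N\to\varphi$ in $L^2$. Since $\nu_\varphi^\otimes(F)$ and $\mathrm{Ent}(\nu_\varphi|\nu_1)$ are continuous in $\varphi\in[0,1]$, all three assertions follow from Theorem 3.1. ∎

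## 5. Identification of the limit

It remains to compute $\mathcal F$ in the settings of Theorems 1.6 and 1.7, and to rewrite its gradient flow as a differential equation.

### 5.1. Γ-convergence of $\mathcal F_N$

For $z\in\mathcal K\cap H^1$ let
$$\mathcal F^0(z)=\tfrac12\mathcal E(z)+\int(\rho_0-\rho_c)z,$$
and let $\mathcal F^0=+\infty$ elsewhere.

**Lemma 5.1.** *Suppose that $\eta^Ndx\to\rho_0\,dx$. Then $\mathcal F_N\xrightarrow{\Gamma}\mathcal F^0$ if and only if $(\eta^N)$ is diffuse. In that case, $z_N\rightsquigarrow z$ implies $\langle\eta^N,z_N\rangle\to\int\rho_0z$.*

*Proof.* Let $(\eta^N)$ be diffuse and $z_N\rightsquigarrow z$. The mollifications $z^{(k)}$ of $z$ are bounded in $L^\infty\cap H^1$, and $\int\rho_0z^{(k)}\to\int\rho_0z$. If $k_N\to\infty$ slowly enough, the cell averages $w_N$ of $z^{(k_N)}$ satisfy $\langle\eta^N,w_N\rangle\to\int\rho_0z$. Since $z_N-w_N\rightsquigarrow0$, the last claim follows.

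This claim gives the Γ-liminf inequality, and shows that cell averages form a recovery sequence.

Conversely, suppose that $(\eta^N)$ is not diffuse. After taking absolute values and rescaling, we find $y_N\rightsquigarrow0$ in $\mathcal K$ with $\langle\eta^N,y_N\rangle\ge\delta>0$ along a subsequence. For $0<\varepsilon<1$,
$$\mathcal F_N(T-\varepsilon y_N)\le\mathcal F^0(T)+C\varepsilon^2-\delta\varepsilon+o(1).$$
For small $\varepsilon$ this violates the Γ-liminf inequality at the constant function $T$. ∎

**Lemma 5.2.** *In the setting of Theorem 1.7, the sequence $(\eta^N)$ is diffuse if $\lambda=\infty$. If $\lambda<\infty$, then $\mathcal F_N$ Γ-converges to*
$$\mathcal F(z)=\mathcal F^0(z)+\int\min_{0\le b\le T}\Big\{\frac\lambda2(z(x)-b)^2+\sigma(x)b\Big\}\,dx.\tag{5.1}$$

*Proof.* Let $m_N=\ell^d\mathbf 1_{\ell\mathbb Z^d}$. Then $m_Ndx\to dx$ and $\|\beta^N-\sigma m_N\|_{L^1}\to0$. Let $q_N$ be the periodic extension of $G_\ell/G_\ell(0)$. It equals $1$ on $\ell\mathbb Z^d$, and $|q_N|\le1$ because $G_\ell$ is positive semidefinite. Furthermore,
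$$-\Delta_Nq_N=\lambda_N(m_N-1),\qquad\mathcal E_N(q_N)=\lambda_N .$$
It follows that $|\langle m_N-1,v\rangle|\le(\mathcal E_N(v)/\lambda_N)^{1/2}$. Taking $v=\sigma y_N$ proves the claim for $\lambda=\infty$.

Now let $\lambda<\infty$. The Poincaré inequality on $\mathbb T_\ell$ gives $\|q_N\|^2_{L^2}\le C(\ell/N)^2\lambda_N$, so $q_N\rightsquigarrow0$. Suppose that $z_N\rightsquigarrow z$ and $m_Nz_Ndx\to b\,dx$.

For smooth $a$, the discrete product rule expresses $\mathcal E_N(z_N,aq_N)-\mathcal E_N(az_N,q_N)$ as the integral of
$$\nabla_Na\cdot(\bar q_N\nabla_Nz_N-\bar z_N\nabla_Nq_N),$$
where bars denote averages over the endpoints of an edge. This integral tends to zero, because $q_N\to0$ and $z_N\to z$ strongly while $\nabla_Nq_N\rightharpoonup0$. Consequently,
$$\mathcal E_N(z_N,aq_N)\to\lambda\int a(b-z),\qquad \mathcal E_N(aq_N)\to\lambda\int a^2.\tag{5.2}$$
The second limit is the first one for $z_N=aq_N$.

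For the lower bound, let $z_N\to z$ with $\mathcal F_N(z_N)$ bounded. Along a subsequence, the limit $b$ exists and satisfies $0\le b\le T$. Since $z_N-aq_N\rightsquigarrow z$, we have $\mathcal E(z)\le\liminf\mathcal E_N(z_N-aq_N)$. Expanding by (5.2) and optimizing over $a$ gives
$$\liminf\mathcal E_N(z_N)\ge\mathcal E(z)+\lambda\int(z-b)^2 .$$
Also $\langle\eta^N,z_N\rangle\to\int(\rho_0z+\sigma b)$, by Lemma 5.1 applied to $\alpha^N$. This proves the Γ-liminf inequality.

For the upper bound, take smooth $z,b\in\mathcal K$, and let $z_N$ be the truncation of $z+(b-z)q_N$ to $[0,T]$. Then $z_N=b$ on $\ell\mathbb Z^d$, and truncation does not increase $\mathcal E_N$. By (5.2),
$$\limsup\mathcal F_N(z_N)\le\mathcal F^0(z)+\int\Big(\frac\lambda2(z-b)^2+\sigma b\Big).$$
Mollification and lower semicontinuity of the upper Γ-limit extend this bound to all $z\in\mathcal K\cap H^1$ and $b\in\mathcal K$. ∎

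### 5.2. Proof of Theorems 1.6 and 1.7

By the two lemmas, Theorem 1.4 applies with $\mathcal F$ given by (5.1), where $\sigma=\lambda=0$ in the case of Theorem 1.6. Let $(z,\xi)$ be the gradient-flow solution and put $r=\rho_c-\xi$, so that $\dot z=1-\Phi(r)$. Define the distribution $\rho_t$ by the first equation in (1.3). Then $\mu_t=\rho_t+(\sigma-\lambda z_t)_+$.

*The limit solves (1.3).* On $[0,T]$, the minimum in (5.1) has $z$-derivative $(\lambda z)\wedge\sigma$. For $\zeta\in H^1\cap L^\infty$ set
$$A_t(\zeta)=\mathcal E(z_t,\zeta)+\int\big(\rho_0+(\lambda z_t)\wedge\sigma-r_t\big)\zeta .$$
On smooth functions, $A_t$ is the distribution $\rho_t-r_t$. For a.e. $t<T$, the subgradient relation says that $A_t(y-z_t)\ge0$ for all $y\in\mathcal K\cap H^1$. Since $z_t\le t<T$, we get $A_t(\zeta)\ge0$ for $\zeta\ge0$, with equality if in addition $\zeta\le Cz_t$.

For smooth $\zeta\ge0$ and $\varepsilon>0$, we may therefore subtract $\zeta\wedge(z_t/\varepsilon)$ from $\zeta$ without changing $A_t$. Young's inequality then gives
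$$0\le A_t(\zeta)=A_t\big((\zeta-z_t/\varepsilon)_+\big)\le\frac\varepsilon4\mathcal E(\zeta)+\int(\rho_0+\sigma)(\zeta-z_t/\varepsilon)_+ .$$
Letting $\varepsilon\to0$ shows that $\rho_t$ is a function and that
$$0\le\rho_t-r_t\le(\rho_0+\sigma)\mathbf 1_{z_t=0}.$$
By continuity in distributions, $0\le\rho_t\le\rho_c+\rho_0+\sigma$ for every $t$.

Almost everywhere on $\{z=0\}$ we have $\dot z=0$, and hence $r=\rho_c$. It follows that $\Phi(\rho)=\Phi(r)=1-\dot z$ a.e., which completes (1.3).

*Uniqueness.* Take two solutions of (1.3) and let $y=z-z'$. Then $-\Delta y=\rho-\rho'-e$ with $|e|\le\lambda|y|$. Since $\Phi$ is monotone and $\bar g$-Lipschitz, $(\rho-\rho')\dot y\le-\dot y^2/\bar g$. Denoting spatial mollification by a subscript $\varepsilon$, we have
$$0\le\tfrac12\mathcal E(y_{\varepsilon,t})=\int_0^t\big\langle(\rho-\rho'-e)_\varepsilon,\dot y_\varepsilon\big\rangle\,ds .$$
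As $\varepsilon\to0$, the first factor converges in $L^1$ and the second converges boundedly a.e. Therefore
$$\int_0^t\|\dot y\|_{L^2}^2\,ds\le\bar g\lambda\int_0^t\|y\|_{L^2}\|\dot y\|_{L^2}\,ds .$$
This yields $\|y_t\|_{L^2}^2\le T\bar g^2\lambda^2\int_0^t\|y_s\|^2_{L^2}ds$, and $y=0$ by Gronwall's lemma. ∎

**Remark 5.3** (Macroscopic condensates). Theorem 1.4 also covers measures $\mu_0$ with atoms.

For $d=1$, the proof of Lemma 5.1 gives $\mathcal F(z)=\frac12\mathcal E(z)+\int z\,d\mu_0-\rho_c\int z$ for every $\mu_0$. The subgradient relation then shows that, for a.e. $t$, the measure $\mu_t-R(\varphi_t)dx$ is non-negative and carried by $\{z_t=0\}$. An atom thus holds the jump rate at its critical value until it has evaporated.

For $d\ge2$, points have vanishing capacity. That is, for any bounded number of sites there are step functions $0\le e_N\le1$, equal to $1$ on these sites, with $\mathcal E_N(e_N)+\|e_N\|_{L^2}\to0$. Replacing a recovery sequence $z_N$ by $z_N\wedge T(1-e_N)$ shows that particles added on these sites change neither $\mathcal F$ nor $z$. Such condensates do not evaporate on the diffusive time scale.
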